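# Spike Amplitudes Near a Degenerate Gradient Catastrophe Point in the Semiclassical Focusing Nonlinear Schrödinger Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solitonless solutions of the semiclassical focusing nonlinear Schrödinger equation near a gradient catastrophe of arbitrary order $k$. Bertola and Tovbis treated the generic case $k=1$. They conjectured that degenerate catastrophes are governed by the Painlevé-I hierarchy, and that the spikes near them have heights that are odd multiples of the background amplitude. We prove both statements. For scattering data with a phase independent of $\epsilon$, every spike converges to a fundamental rational breather of some order $n\le k$, whose height is $2n+1$ times the background. The independence of $\epsilon$ cannot be dropped: perturbations of the phase that vanish with $\epsilon$ produce every rational breather of order at most $k$, and every height in $[3,2k+1]$. The proof extends the Schlesinger–Darboux method that Lu and Miller developed for the sine-Gordon equation.

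## 1. Introduction

We consider the focusing nonlinear Schrödinger (NLS) equation
$$i\epsilon q_t+\epsilon^2q_{xx}+2|q|^2q=0\tag{1.1}$$
in the limit $\epsilon\downarrow0$. The equation models wave envelopes in optical fibers and on deep water. To leading order, the amplitude and wavenumber of a modulated plane wave obey an elliptic quasilinear system, whose solutions typically end in a gradient catastrophe. Near that point $q$ develops spikes of width $\mathcal O(\epsilon)$.

For a generic catastrophe, Bertola and Tovbis [3] proved that the spikes sit at the poles of a tritronquée solution of the Painlevé-I equation. Each one is a Peregrine breather, three times as high as the background. In the abstract and introduction of that paper they conjectured that

* the Painlevé-I hierarchy occurs at degenerate catastrophe points, and
* the amplitudes of the spikes near any such point in the genus-zero phase are odd multiples of the amplitude at the point itself.

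The second statement does not follow from identifying the spikes with rational breathers. A breather of order $n$ has $n-1$ complex shape parameters, and its height varies continuously with them. One must show that the semiclassical limit selects special values of these parameters. We show that it always selects the value zero.

### 1.1. Solitonless solutions and catastrophes of order $k$

As in [3, 20], solutions are specified by a reflection coefficient $e^{2if(z)/\epsilon}$. The phase $f:\mathbb R\to\mathbb C$ is continuous, and $\operatorname{Im}f(z)\ge c|z|$ for large $|z|$, with $c>0$.

**Riemann–Hilbert Problem 1.1.** Put $r(z):=e^{2i(f(z)+xz+2tz^2)/\epsilon}$. Find a $2\times2$ matrix $\mathbf M(z)$ with the following properties.

* **Analyticity and normalization:** $\mathbf M-\mathbb I$ lies in the Hardy space $H^2$ of each half-plane $\mathbb C_\pm$.
* **Jump condition:** $\mathbf M_+=\mathbf M_-\begin{bmatrix}1+|r|^2&\bar r\\ r&1\end{bmatrix}$ on $\mathbb R$.

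The jump matrix is positive definite, so there is a unique solution [24]. It satisfies $\det\mathbf M=1$ and $\mathbf M(\bar z)^\dagger=\mathbf M(z)^{-1}$. The function $q(x,t):=-2\lim_{z\to i\infty}zM_{12}(z)$ is a smooth solution of (1.1).

Using the symmetries of (1.1), we place the catastrophe at $(x,t)=(0,0)$ and make the background there equal to $e^{2it/\epsilon}$. The branch point of the genus-zero $g$-function is then $z=i$. For $k\ge1$ and $\tau=(\tau_0,\dots,\tau_k)\in\mathbb C^{k+1}$ put
$$\vartheta(\zeta;\tau):=(-1)^{k+1}\frac{4}{2k+3}\zeta^{2k+3}+\sum_{j=0}^k\tau_j\zeta^{2j+1},\qquad \alpha_j:=\frac{2\pi j}{2k+3}.$$

Let $\nu<\mu'<\mu$ be real. Consider smooth simple arcs $\gamma,\ell_+,\beta,\ell_-$ that leave $i$ in this counterclockwise order and end at $\nu,\mu',\mu,\mu$ respectively. They meet each other and $\mathbb R$ only at endpoints, and $\gamma,\ell_\pm$ are transversal to $\mathbb R$. Let $\Omega_0,\Omega_+,\Omega_-$ be the bounded domains in $\mathbb C_+$ between $\gamma$ and $\ell_+$, between $\ell_+$ and $\beta$, and between $\beta$ and $\ell_-$. Let $\overline\Omega$ be the closure of their union.

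**Definition 1.1.** The origin is a *gradient catastrophe point of order $k$* for the $\epsilon$-independent phase $f$ if such arcs can be chosen so that the following hold.

1. $f$ extends from $[\nu,\mu]$ to a function continuous on $\overline\Omega$ and analytic at each point of $\overline\Omega\cap\mathbb C_+$.
2. There is a function $g$, analytic in $\mathbb C_+\setminus\beta$, continuous up to the boundary, imaginary on $\mathbb R$ and $\mathcal O(z^{-1})$ at infinity, such that $\phi:=2if-2g$ satisfies $\phi_++\phi_-=0$ on $\beta$.
3. Except at $i$ and $\mu$, $\operatorname{Re}\phi<0$ on $\gamma$ and $\operatorname{Re}\phi>0$ on $\ell_\pm$. For some $c>0$, $\operatorname{Re}\phi\ge c|z-\mu|$ on $[\mu',\mu]$ and on $\ell_-$ near $\mu$, while $\operatorname{Im}f\ge c|z-\mu|$ on $\mathbb R\setminus(\nu,\mu)$.
4. Near $i$ we have $\phi=2\vartheta(W^{1/2};0)$, where $W$ is conformal and $W(i)=0$. The map $W$ sends $\ell_-,\gamma,\ell_+,\beta$ into the rays with arguments $\alpha_{-k-1},\alpha_p,\alpha_{k+1},\pi$, where $|p|\le k$ and $p\equiv k \pmod 2$.

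Conditions 1–3 describe the usual genus-zero configuration, with band $\beta$, gap $\gamma$ and lens boundaries $\ell_\pm$, and with a nondegenerate crossing of the real axis at $\mu$. Condition 4 says that $\phi$ vanishes like $(z-i)^{k+3/2}$ and that the arcs have been straightened near $i$. In the terminology of [19], this is a breaking point of degree $k+\frac32$. The generic catastrophe has $k=1$.

**Proposition 1.1.** *For every $k\ge1$ there is a phase $f$ satisfying Definition 1.1.*

An explicit example is given in Appendix A. From now on we assume Definition 1.1. On $\mathbb C_+\setminus\beta$ put
$$w:=\Big(\frac{z-i}{z+i}\Big)^{1/2},\qquad R:=(z+i)w=(z^2+1)^{1/2},$$
where $w\to1$ and $w^{1/2}\to1$ as $z\to\infty$. Then $\zeta_0:=W^{1/2}$ is an odd analytic function of $w$:
$$\zeta_0(w)=\kappa^{-1}(w-\kappa_1w^3+\cdots),\qquad\kappa\ne0.\tag{1.2}$$

We also unfold the catastrophe. Let $P$ be a small real polynomial of degree at most $2k+1$. Put $f_P:=f+(RP)_{\rm pol}$, where the subscript denotes the polynomial part at infinity. This change of phase applies commuting flows of the NLS hierarchy. Write $q_\epsilon[P]$ for the value at $(0,0)$ of the solution with phase $f_P$. Since $(R\cdot(x+2tz))_{\rm pol}=xz+2tz^2+t$, the value of that solution at $(x,t)$ is
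$$e^{2it/\epsilon}q_\epsilon[P+x+2tz].\tag{1.3}$$

Lemma 4.1 below provides a real-analytic local diffeomorphism $P\mapsto s(P)\in\mathbb C^{k+1}$ with $s(0)=0$. The scaled variables are
$$\delta:=\epsilon^{1/(2k+3)},\qquad\tau_j:=\delta^{2j-2k-2}s_j(P),\qquad v:=-2\kappa\,\delta^{-2k-2}(x+2it).\tag{1.4}$$
If $P=x+2tz$ and $v$ is bounded, then $\tau=(v,0,\dots,0)+\mathcal O(\delta^2)$.

### 1.2. Main results and discussion

Let primes denote derivatives in $\tau_0$. Define differential polynomials $\mathcal R_j[y]$ by requiring that $\mathcal R=\sum_{j\ge0}\mathcal R_j\xi^{-j}$, with $\mathcal R_0=1$, satisfy
$$4(\xi+2y)\mathcal R^2-2\mathcal R\mathcal R''+(\mathcal R')^2=4\xi.\tag{1.5}$$
Thus $\mathcal R_1=-y$ and $\mathcal R_2=\frac14(6y^2-y'')$. The $k$-th equation of the Painlevé-I hierarchy is
$$4(-1)^{k+1}\mathcal R_{k+1}[y]+\sum_{j=0}^k(2j+1)\tau_j\mathcal R_j[y]=0.\tag{1.6}$$

Riemann–Hilbert Problem 3.1 defines a solution $y(\tau)$ with three nonzero Stokes multipliers, and a function $h$ with $h'=y$. They depend only on $k$ and $p$. For $k=1$ and $\tau_1=0$, $y$ is a tritronquée solution of $y''=6y^2+\tau_0$.

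The function $h$ is meromorphic in $\tau_0$. At each point $\tau$ its residue is $-\frac12n(n+1)$ for an integer $0\le n\le k$, which we call the *order* of $\tau$.

**Theorem 1.1 (Corrections away from the poles).** *Uniformly for $\tau$ in compact sets of points of order $0$,*
$$q_\epsilon[P]=\exp\Big(4i\delta\operatorname{Im}\{\kappa h(\tau)\}-4\delta^2\operatorname{Re}\{\kappa^2y(\tau)\}\Big)+\mathcal O(\delta^3).$$

To describe the spikes we need the rational breathers. Let $\theta(w)$ be an odd analytic germ. Take the Taylor polynomials of degree $2n-1$ of the functions $w^{2j}e^{\theta(w)}$, $0\le j<n$. Let $\psi_1,\dots,\psi_n$ be an orthonormal basis of their span, for the inner product in which the monomials are orthonormal. Put
$$\mathcal Q_n(\theta):=(-1)^n\Big(1+2\sum_{j=1}^n\psi_j(-1)\overline{\psi_j(1)}\Big),\qquad B_n(X,T;\theta):=\mathcal Q_n(\theta+\theta^{X,T}),\tag{1.7}$$
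where
$$\theta^{X,T}:=iR\cdot(X+2Tz)=-\frac{2w}{1-w^2}\Big(X+2iT\frac{1+w^2}{1-w^2}\Big).$$

The function $B_n$ is rational in $(X,T)$, and $e^{2iT}B_n$ is the rational breather of order $n$ with parameters $\theta$. That it solves (1.1) with $\epsilon=1$ also follows from Theorem 1.4. The *fundamental* breather is $B_n(X,T):=B_n(X,T;0)$. For example,
$$B_1(X,T)=1-\frac{4(1+4iT)}{1+4X^2+16T^2}$$
is the Peregrine breather. We show in Section 2 that $B_n\to1$ at infinity and that
$$\max_{X,T}|B_n(X,T)|=|B_n(0,0)|=2n+1.\tag{1.8}$$

**Theorem 1.2 (Uniform approximation near a pole).** *Let $\tau^*$ have order $n$. There are a neighborhood $\mathcal N$ of $\tau^*$, independent of $\epsilon$, and a polynomial $\theta(\zeta;\tau)=\sum_{j<n}\theta_j(\tau)\zeta^{2j+1}$, with coefficients analytic in $\mathcal N$ and vanishing at $\tau^*$, such that*
$$q_\epsilon[P]=\mathcal Q_n\big(\theta(\zeta_0(w)/\delta;\tau)\big)+\mathcal O(\delta)$$
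*uniformly for $\tau\in\mathcal N$. In particular, $|q_\epsilon[P]|\le 2k+1+\mathcal O(\delta)$ for bounded $\tau$.*

The next theorem is the principal result. Together with Theorem 1.1 it proves the conjecture.

**Theorem 1.3 (Odd multiples).** *Let $q$ be the solution with phase $f$. To each pole $v^*$ of $y(\cdot,0,\dots,0)$, of order $n$, one can attach finitely many integers $n_j\ge1$ and points $(x_j(\epsilon),t_j(\epsilon))$ with the following properties.*

1. *We have $\sum_jn_j(n_j+1)=n(n+1)$. The $v$-coordinates of the points tend to $v^*$, and their mutual distances divided by $\epsilon$ tend to infinity.*
2. *For every compact $K\subset\mathbb C$, uniformly for $v\in K$,*
$$e^{-2it/\epsilon}q(x,t)=1+\sum_j\Big[B_{n_j}\Big(\frac{x-x_j}{\epsilon},\frac{t-t_j}{\epsilon}\Big)-1\Big]+o(1),\tag{1.9}$$
*where the sum runs over the points attached to the poles in $K$.*
3. *If $|\kappa_1+2|\ne1$ and $v^*\ne0$, then every $n_j$ equals $1$.*

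*In particular, the limiting height of every spike is one of $3,5,\dots,2k+1$.*

The function $y(\cdot,0,\dots,0)$ has infinitely many poles by a theorem of Shimomura [17], so spikes do occur. We do not decide whether any of these poles has order greater than $1$, and the theorem holds in either case. In the unfolded problem the maximal order $k$ is always attained, with the following consequence.

**Theorem 1.4 (Sharpness).** *For every $n\le k$ and every odd polynomial $\theta$ there are real polynomials $P_\epsilon=\mathcal O(\delta^2)$ such that the solution with phase $f_{P_\epsilon}$ satisfies*
$$q(\epsilon X,\epsilon T)\to e^{2iT}B_n(X,T;\theta)$$
*locally uniformly. Every number in $[3,2k+1]$ is the height $\max|B_n(\cdot,\cdot\,;\theta)|$ of such a limit.*

Thus the bound $2k+1$ is optimal. For $k\ge2$, the odd-multiple law fails once the phase is allowed to vary with $\epsilon$.

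### 1.3. Relation to earlier work

Dubrovin, Grava and Klein [8] predicted the role of the tritronquée solution, and Bertola and Tovbis [3] proved the case $k=1$ of Theorems 1.1 and 1.3. Lu and Miller [12] proved the analogous results for a simple catastrophe of the sine-Gordon equation. Claeys [6] treated degenerate catastrophes of the Korteweg–de Vries equation. There the relevant solutions of (1.6) have no real poles, and no spikes arise.

Higher rational breathers and their heights are well known; see [2, 4, 21]. Yang and Yang [22, 23] and Lin and Ling [11] showed that these exact solutions split according to the roots of Adler–Moser polynomials, for parameters that grow in prescribed ways. This picture underlies our proof of Theorem 1.3. Here, however, the parameters are not known explicitly, and the splitting may take place on several scales. We do not need the simplicity of the nonzero roots of the Yablonskii–Vorob'ev hierarchy, conjectured in [7].

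The Grassmannian language of Section 2 comes from Segal and Wilson [16] and Pressley and Segal [15]. The use of an anharmonic oscillator in Lemma 3.5 follows Masoero's treatment of $k=1$ [13].

### 1.4. Outline and techniques

We take three ideas from [12]. First, the $g$-function is allowed to be more singular at the branch point, so that it depends smoothly on the parameters. Second, near a pole the Painlevé parametrix is replaced by a Schlesinger transform, with the same jumps and different growth. Third, the resulting mismatch is a Darboux transformation of the background.

For $k\ge2$ the parameters of this Darboux transformation need not be bounded. We therefore regard it as a point of a compact space of lattices, and all estimates are uniform on that space. The odd multiples then come from parity. The breather parameters scale with odd powers of $\delta$, whereas for a fixed phase the data depend only on $\delta^2$.

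Section 2 treats the lattices and Section 3 the Painlevé problem. Section 4 contains the steepest descent analysis. Sections 5–7 prove the theorems.

### 1.5. Notation

We use
$$\sigma_3=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad\sigma_+=\begin{bmatrix}0&1\\0&0\end{bmatrix},\quad\sigma_-=\begin{bmatrix}0&0\\1&0\end{bmatrix},\quad\mathbf J=\sigma_+-\sigma_-.$$
The Frobenius norm is $|\mathbf A|$. On an oriented arc, the subscript $+$ refers to the left side. The ring of analytic germs at $w=0$ is $\mathcal H$, and $\mathcal E$ is the subring of even germs.

## 2. Lattices and Rational Breathers

### 2.1. Lattices and frames

For a meromorphic germ $\chi$ define the row vector
$$[\chi](w):=(2w)^{-1/2}\big(\chi(w),\ i\chi(-w)\big).$$
We call $\chi$ its *symbol*. We have $[\chi](e^{i\pi}w)=[\chi](w)\mathbf J$, and $[e^\theta\chi]=[\chi]e^{\theta\sigma_3}$ for odd $\theta$. The matrix with rows $[\chi_1],[\chi_2]$ has determinant
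$$\frac{i}{2w}\big(\chi_1(w)\chi_2(-w)-\chi_1(-w)\chi_2(w)\big).\tag{2.1}$$
We call this matrix a *frame* if $\chi_1,\chi_2$ are Laurent polynomials and the determinant is $1$. Let $\mathbf Z_n$ be the frame with symbols $w^{-n}$ and $i(-1)^nw^{n+1}$.

A *lattice of order $n\ge0$* is an $\mathcal E$-module
$$\Lambda_n(\theta):=e^\theta\big(w^{-n}\mathcal E+w^{n+1}\mathcal E\big)=w^{-n}e^\theta\mathcal E+w^n\mathcal H,\qquad\theta=\sum_{j\ge0}\theta_jw^{2j+1}.$$
It determines, and is determined by, $n$ and $\theta_0,\dots,\theta_{n-1}$. The only lattice of order $0$ is $\mathcal H$. Substitution of an odd local coordinate $\zeta(w)$ gives $\Lambda_n(\theta)\circ\zeta=\Lambda_n(\theta\circ\zeta)$.

Let $\mathcal X_N$ be the set of lattices of order at most $N$. Reducing modulo $w^N\mathcal H$, we regard it as a subset of the Grassmannian of $N$-planes in $\operatorname{span}\{w^{-N},\dots,w^{N-1}\}$.

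**Lemma 2.1.** *The symbols of a frame generate a lattice over $\mathcal E$. The set $\mathcal X_N$ is compact, and the lattices of order $N$ are dense in it.*

*Proof.* By (2.1), the valuations at $0$ of the two symbols have sum at most $1$, with equality exactly when their parities differ. If the parities agree, a row operation over $\mathcal E$ raises one valuation. We thus reach generators with valuations $-n$ and $n+1$. Up to a unit of $\mathcal E$ the first is $w^{-n}e^\theta$. Subtracting a multiple of it from the second gives $w^{n+1}e^\theta$, again up to a unit.

Consider an $N$-plane whose preimage $\Lambda$ satisfies $w^2\Lambda\subset\Lambda$. The valuations of its elements form two progressions of step $2$ and opposite parity. Counting dimensions shows that their initial terms sum to $1$, so $\Lambda\in\mathcal X_N$ as before. Hence $\mathcal X_N$ is defined by a closed condition.

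If $\tanh\theta=aw$, then $\Lambda_n(\theta)$ is spanned modulo $w^n\mathcal H$ by $w^{2j-n}(1+aw)$, $0\le j<n$. It tends to $\Lambda_{n-1}(0)$ as $a\to\infty$. Multiplication by an arbitrary $e^{\tilde\theta}$ and induction give the density. ∎

Two frames with the same lattice differ by a left factor that is a Laurent polynomial in $w^2$ and is analytic at $0$. This factor is therefore a polynomial in $w^2$, of determinant $1$.

### 2.2. Unitary frames

For an $N$-plane $\Lambda$ with orthonormal basis $\psi_1,\dots,\psi_N$ put
$$\mathcal Q(\Lambda):=(-1)^N+2\sum_j\psi_j(-1)\overline{\psi_j(1)}.\tag{2.2}$$
This is a smooth function on the Grassmannian. Taking $N=n$ gives $\mathcal Q(\Lambda_n(\theta))=\mathcal Q_n(\theta)$.

**Lemma 2.2.** *Each $\Lambda\in\mathcal X_N$ has a frame $\mathbf Y(w;\Lambda)$ that is unitary for $|w|=1$, equals $\mathbb I$ at $w=1$, and depends continuously on $\Lambda$. Its symbols involve only the powers $w^{-N},\dots,w^{N+1}$, and*
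$$-2\lim_{z\to\infty}zY_{12}(w;\Lambda)=\mathcal Q(\Lambda).\tag{2.3}$$
*Neither $\mathbf Y$ nor $\mathcal Q(\Lambda)$ depends on $N$. If $\Lambda$ has order $n$, then $|\mathcal Q(\Lambda)|\le2n+1$.*

*Proof.* Let $H$ be the closure in $L^2(S^1)$ of the Laurent polynomials in $\Lambda$. It is the orthogonal sum of the $N$-plane and $w^NH^2(S^1)$. The space $H\ominus w^2H$ is two-dimensional, lies in $\operatorname{span}\{w^{-N},\dots,w^{N+1}\}$, and varies continuously with $\Lambda$. Let $\chi_1,\chi_2$ be an orthonormal basis of it. These functions generate $\Lambda$ by Nakayama's lemma.

The functions $w^{2j}\chi_a$, $j\ge0$, form an orthonormal basis of $H$. Hence the even part of $\chi_a\bar\chi_b$ on $S^1$ is $\delta_{ab}$, so the matrix $\mathbf Y$ with rows $[\chi_a]$ is unitary there. A unique unitary change of basis gives $\mathbf Y(1)=\mathbb I$.

The determinant of $\mathbf Y$ is a Laurent polynomial of modulus $1$ on $S^1$, so it is a monomial. It is finite and nonzero at $0$, because the rows of $\mathbf Z_ne^{\theta\sigma_3}$ give another basis of $\Lambda$. Thus $\det\mathbf Y=1$.

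We compute the reproducing kernel of $H$ in two orthonormal bases:
$$\mathcal K(w,w')=\frac{\sum_a\chi_a(w)\overline{\chi_a(w')}}{1-(w\overline{w'})^2}=\sum_j\psi_j(w)\overline{\psi_j(w')}+\frac{(w\overline{w'})^N}{1-w\overline{w'}}.$$
It follows that
$$Y_{12}(w)=\big(\mathbf Y(1)^\dagger\mathbf Y(w)\big)_{12}=\tfrac i2w^{-1/2}(1-w^2)\mathcal K(-w,1).$$
Since $1-w^2=2i/(z+i)$ and $2\mathcal K(-1,1)=\mathcal Q(\Lambda)$, this proves (2.3). It also gives $|\mathcal Q(\Lambda)|=2|\partial_wY_{12}(1)|$.

On the circle, $Y_{12}$ is a trigonometric sum bounded by $1$, with frequencies of modulus at most $n+\frac12$. Bernstein's inequality gives $|\partial_wY_{12}(1)|\le n+\frac12$. ∎

Formula (1.7) gives $\mathcal Q_n(0)=(-1)^n(2n+1)$, so (1.8) follows.

### 2.3. Adler–Moser polynomials

For $\Lambda\in\mathcal X_N$, consider the map sending $\chi\in\Lambda/w^N\mathcal H$ to the coefficients of $w^0,\dots,w^{N-1}$ in $e^{uw}\chi$. Let $\Theta_\Lambda(u)$ be its determinant. Identities between these polynomials are understood up to nonzero constant factors.

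**Lemma 2.3.**

1. *$\Theta_{\Lambda_n(\theta)}$ can be taken monic of degree $\frac12n(n+1)$, with coefficients polynomial in the $\theta_j$. For $\theta=0$ it is a power of $u$.*
2. *$\Theta_{e^{u_0w}\Lambda}(u)=\Theta_\Lambda(u+u_0)$ and $\Theta_{\Lambda\circ(w/\lambda)}(u)=\Theta_\Lambda(\lambda u)$.*
3. *If a sequence in $\mathcal X_N$ converges to $\Lambda$, the roots that do not escape to infinity converge, with multiplicity, to the roots of $\Theta_\Lambda$.*
4. *$\Theta_\Lambda(0)=0$ if and only if $\Lambda\cap w^{-1}\mathbb C[w^{-1}]\ne0$. Otherwise $\Lambda$ contains a unique polynomial $1+c_1w^{-1}+\cdots$ in $w^{-1}$, and $c_1=\Theta_\Lambda'(0)/\Theta_\Lambda(0)$.*

*Proof.* The map is unipotent on $w^n\mathcal H/w^N\mathcal H$, so we may take $N=n$. Write $e^{uw+\theta}=\sum S_mw^m$. In the basis $w^{2j-n}e^\theta$ the determinant is $\det(S_{n+l-2j})_{l,j=0}^{n-1}$. By the Jacobi–Trudi formula this is the Schur polynomial of the partition $(n,\dots,1)$, which is the Adler–Moser polynomial [1, 16]. This proves statement 1.

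Statement 2 follows from the definition. Statement 3 holds because $\Theta_\Lambda$ is linear in the Plücker coordinates and never vanishes identically on $\mathcal X_N$.

The first part of statement 4 is again the definition. If $\Theta_\Lambda(0)\ne0$, choose the basis $\chi_j\in w^j+w^{-1}\mathbb C[w^{-1}]$. Then $\Theta_\Lambda'(0)/\Theta_\Lambda(0)$ is the sum over $j$ of the coefficient of $w^j$ in $w\chi_j$. Only $j=0$ contributes. ∎

This explains why $B_n(X,T;\theta)\to1$ as $\lambda:=|X+2iT|\to\infty$, locally uniformly in $\theta$. Every limit of $\Lambda_n(\theta+\theta^{X,T})\circ(w/\lambda)$ is $\Lambda_n(u_0w)$ with $|u_0|=2$. All roots for the unscaled lattice therefore escape, so that lattice tends to $\mathcal H$. Finally, $\mathcal Q(\mathcal H)=1$.

We also use the following published fact.

**(YV)** For $a\ne0$, $\Theta_{\Lambda_n(aw^3)}$ is a rescaled Yablonskii–Vorob'ev polynomial [10], and all its roots are simple [9].

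The next lemma is the source of the odd multiples.

**Lemma 2.4.** *Let $\Lambda(\delta)$ be a lattice of order $n$ whose parameters $\theta_j$ are convergent power series in $\delta^{2/D}$. Let $\omega=2a/(D\rho)$, where $a,\rho$ are coprime positive integers. Then $\Lambda(\delta)\circ(w/\delta^\omega)$ has a limit as $\delta\downarrow0$, and the limit is invariant under $w\mapsto e^{2\pi i/\rho}w$. If $\rho$ is even, the limit is $\Lambda_{n'}(0)$ for some $n'\le n$.*

*Proof.* Index the Plücker coordinates by sets $I$ of exponents of $w$, and let $|I|$ be the sum of the exponents in $I$. The substitution $w\mapsto cw$ multiplies the $I$-th coordinate by $c^{|I|}$. The rescaled lattice therefore has coordinates $\pi_I(\delta)\delta^{-\omega|I|}$, where each $\pi_I$ is a power series in $\delta^{2/D}$.

The projective limit exists, and its nonzero coordinates are those with the smallest leading exponent. For two such indices, $\omega(|I|-|I'|)\in\frac2D\mathbb Z$, so $|I|\equiv|I'|\pmod\rho$. This is the asserted invariance.

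If $\rho$ is even, the limit $\Lambda_{n'}(\theta)$ is invariant under $w\mapsto-w$. Thus $\Lambda_{n'}(\theta)=\Lambda_{n'}(-\theta)$, and its parameters vanish. ∎

## 3. The Riemann–Hilbert Problem for the Painlevé-I Hierarchy

**Riemann–Hilbert Problem 3.1.** Put $\zeta:=\xi^{1/2}$ (principal branch) and $\vartheta:=\vartheta(\zeta;\tau)$. Find $\mathbf T(\xi;\tau)$ with the following properties.

* **Analyticity:** $\mathbf T$ is analytic off the rays with arguments $\alpha_{\pm(k+1)},\alpha_p,\pi$, and continuous up to them.
* **Jump conditions:** With the first three rays oriented outward,
$$\mathbf T_+=\mathbf T_-(\mathbb I+e^{-2\vartheta}\sigma_+)\ \text{ for }\arg\xi=\alpha_{\pm(k+1)},\qquad\mathbf T_+=\mathbf T_-(\mathbb I-e^{2\vartheta}\sigma_-)\ \text{ for }\arg\xi=\alpha_p.$$
Also $\mathbf T(\xi+i0)=\mathbf T(\xi-i0)\mathbf J$ for $\xi<0$.
* **Normalization:** $\mathbf T=(\mathbb I+\mathbf T_1\xi^{-1}+\mathcal O(\xi^{-2}))\mathbf Z_0(\zeta)$ as $\xi\to\infty$.

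When $\mathbf T$ exists we put $h:=-iT_{1,12}$ and $y:=h'$. A *row solution* is a row vector with the stated analyticity and jumps.

### 3.1. Regularization near a pole

**Lemma 3.1.** *For each $\tau^*$ there are an integer $n\ge0$, a neighborhood $\mathcal N$ of $\tau^*$, and a matrix $\widehat{\mathbf T}(\xi;\tau)$ of row solutions, analytic in $\tau\in\mathcal N$ and of determinant $1$, such that*
$$\widehat{\mathbf T}=\mathbf S\mathbf Z_n(\zeta),\qquad\mathbf S\sim\mathbb I+\sum_{j\ge1}\mathbf S_j(\tau)\xi^{-j},\qquad S_{12}(\xi;\tau^*)=\mathcal O(\xi^{-n-1}).\tag{3.1}$$
*The expansion is uniform in $\tau$. It remains valid when $\widehat{\mathbf T}$ is continued analytically from any of its four sectors to a slightly larger sector.*

*Proof.* Let $\mathbf C$ take the values
$$\mathbb I,\qquad\mathbb I+\sigma_+,\qquad(\mathbb I+\sigma_+)(\mathbb I-\sigma_-),\qquad(\mathbb I+\sigma_+)(\mathbb I-\sigma_-)(\mathbb I+\sigma_+)=\mathbf J$$
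in the four sectors, listed counterclockwise from $\arg\xi=-\pi$. Then $\mathbf T^0:=\mathbf Ce^{\vartheta\sigma_3}$ has the required jumps.

First take $\tau=\tau^*$. The three triangular jumps tend to $\mathbb I$ faster than any power. Solving a small-norm problem on the distant parts of those rays gives a matrix $\mathbf T^\infty$ of determinant $1$ with the required jumps for large $|\xi|$. Moreover $\mathbf T^\infty\mathbf Z_0^{-1}$ has an asymptotic series in $\xi^{-1}$ beginning with $\mathbb I$.

The ratio $\mathbf T^0(\mathbf T^\infty)^{-1}$ is single-valued and analytic for large $|\xi|$. By Birkhoff factorization it equals $\mathbf A^{-1}\mathbf B$, with $\mathbf A$ entire, $\mathbf B$ meromorphic at infinity, and both of determinant $1$. The rows of $\mathbf A\mathbf T^0=\mathbf B\mathbf T^\infty$ are row solutions. They are asymptotic to $[\chi_1](\zeta)$ and $[\chi_2](\zeta)$, for formal Laurent series $\chi_a$ in $\zeta^{-1}$.

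By (2.1), $\deg\chi_1+\deg\chi_2\ge1$, with equality exactly when the parities differ. If the parities agree, a row operation polynomial in $\xi$ lowers one degree. After finitely many operations and a constant normalization,
$$\chi_1=\zeta^{-n}(1+\mathcal O(\zeta^{-1})),\qquad\chi_2=i(-1)^n\zeta^{n+1}(1+\mathcal O(\zeta^{-1})).\tag{3.2}$$
Equivalently, $S_{11},S_{22}=1+\mathcal O(\xi^{-1})$, $S_{12}=\mathcal O(\xi^{-n-1})$ and $S_{21}=\mathcal O(\xi^n)$. Subtracting a polynomial multiple of the first row from the second gives (3.1) at $\tau^*$.

For nearby $\tau$, seek $\widehat{\mathbf T}(\xi;\tau)=\mathbf X\widehat{\mathbf T}(\xi;\tau^*)$ with $\mathbf X\to\mathbb I$. The jump of $\mathbf X$ lies on three rays. It is Hölder continuous, equals $\mathbb I$ at $0$, and is $\mathbb I+\mathcal O(|\tau-\tau^*|(1+|\xi|)^{-m})$ for every $m$. Small-norm theory gives $\mathbf X$, analytic in $\tau$ and with a uniform expansion. The last assertion holds because the exponentials also decay in small sectors around the rays. ∎

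The larger sectors allow (3.1) to be differentiated. By Liouville's theorem, every row solution of polynomial growth is a combination of the rows of $\widehat{\mathbf T}$ with coefficients polynomial in $\xi$. It follows from (3.2) that

> $n$ is the largest integer for which there is a nonzero row solution of size $\mathcal O(|\zeta|^{-n-1/2})$ at $\tau^*$.

We take this as the definition of the order of $\tau^*$. Lemma 3.4 shows that it agrees with the one in the introduction. When $n=0$ we have $\widehat{\mathbf T}=\mathbf T$.

**Lemma 3.2.** *We have $n\le k$. For $\tau\in\mathcal N$ there is a frame $\mathbf F(\zeta;\tau)$, with lattice $\Lambda_n(\theta(\cdot;\tau))$, such that uniformly*
$$\widehat{\mathbf T}=\mathbf F(\zeta;\tau)\big(\mathbb I+\mathbf H(\tau)\zeta^{-1}+\mathcal O(\zeta^{-2})\big).\tag{3.3}$$
*Here $\mathbf H$ and $\theta_0,\dots,\theta_{n-1}$ are analytic, and $\theta_j(\tau^*)=0$. The matrix $(\partial\theta_l/\partial\tau_j)_{l,j<n}$ is invertible at $\tau^*$.*

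*Proof.* Let $b=\sum_{j=1}^nb_j(\tau)\xi^{-j}$ be the truncated expansion of $S_{12}/S_{22}$. It vanishes at $\tau^*$. Put $\mathbf F:=(\mathbb I+b\sigma_+)\mathbf Z_n$. Its lattice is $\Lambda_n(\theta)$, where
$$\tanh\theta\equiv i(-1)^n\zeta^{2n+1}b\pmod{\zeta^{2n+1}}.$$

The matrix $(\mathbb I-b\sigma_+)\mathbf S$ is $\mathbb I+\mathcal O(\xi^{-1})$, and its $(1,2)$ entry is $\mathcal O(\xi^{-n-1})$. Now $\mathbf Z_n$ is $\zeta^{-(n+1/2)\sigma_3}$ times a constant matrix. The diagonal conjugation multiplies the $(1,2)$ entry by $\zeta^{2n+1}$ and divides the $(2,1)$ entry by the same factor. This proves (3.3).

The matrix $\boldsymbol\Psi:=\widehat{\mathbf T}e^{-\vartheta\sigma_3}$ has constant jumps. Hence, for $\partial=\partial_\xi$ or $\partial_{\tau_j}$, the function
$$(\partial\boldsymbol\Psi\,\boldsymbol\Psi^{-1})_{12}=\widehat T_{11}\partial\widehat T_{12}-\widehat T_{12}\partial\widehat T_{11}+2\widehat T_{11}\widehat T_{12}\,\partial\vartheta\tag{3.4}$$
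is entire in $\xi$. At $\tau^*$, (3.2) gives $2\widehat T_{11}\widehat T_{12}=i(-1)^n\zeta^{-2n-1}(1+\mathcal O(\xi^{-1}))$.

For $\partial=\partial_\xi$, (3.4) is therefore asymptotic to a nonzero multiple of $\xi^{k-n}$. This forces $n\le k$.

For $\partial=\partial_{\tau_j}$ with $j<n$, the first two terms of (3.4) equal $S_{11}\partial S_{12}-S_{12}\partial S_{11}$. Thus (3.4) tends to zero, and so it vanishes identically. We obtain $\partial S_{12}=-i(-1)^n\xi^{j-n}(1+\mathcal O(\xi^{-1}))$. Consequently $\partial_{\tau_j}\theta$ is a monic polynomial of degree $2j+1$ at $\tau^*$, and the Jacobian matrix is unipotent. ∎

### 3.2. Rescaled lattices

For $\tau\in\mathcal N$ and $\lambda>0$ define
$$\Lambda(\tau,\lambda):=\Lambda_n\big(\theta(w/\lambda;\tau)\big)\in\mathcal X_n.$$
In particular, $\Lambda(\tau^*,\lambda)=\Lambda_n(0)$.

**Lemma 3.3.** *Suppose that, along a sequence, $\tau\to\tau^*$, $\lambda\to0$ and $\Lambda(\tau,\lambda)\to\Lambda$. If $(\tilde\tau_j-\tau_j)/\lambda^{2j+1}\to\eta_j$ for $0\le j\le k$, then*
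$$\Lambda(\tilde\tau,\lambda)\to e^{\eta}\Lambda,\qquad\eta(w):=\sum_{j=0}^k\eta_jw^{2j+1}.$$

*Proof.* By compactness we may assume that $\Lambda(\tilde\tau,\lambda)\to\tilde\Lambda$. Put $\zeta=w/\lambda$. By (3.3), on the half-circle $|w|=1$, $\operatorname{Re}w\ge0$, the matrix $\widehat{\mathbf T}$ equals $\mathbf Y(w;\Lambda(\tau,\lambda))(\mathbb I+\mathcal O(\lambda))$ up to a polynomial left factor of determinant $1$. The same holds at $\tilde\tau$.

The matrices $\boldsymbol\Psi$ at $\tau$ and $\tilde\tau$ have the same jumps. Hence there are entire matrices $\mathbf B$ of determinant $1$ such that, uniformly on the half-circle,
$$\mathbf Y(w;\tilde\Lambda)+o(1)=\mathbf B(w^2)\big(\mathbf Y(w;\Lambda)e^{\eta\sigma_3}+o(1)\big).$$
Thus $\mathbf B$ converges uniformly on the unit circle, and so in the unit disk. In the limit, $\mathbf Y(w;\tilde\Lambda)$ and $\mathbf Y(w;\Lambda)e^{\eta\sigma_3}$ differ by a left factor analytic and invertible at $0$. This means $\tilde\Lambda=e^\eta\Lambda$. ∎

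**Lemma 3.4.** *The function $h$ is meromorphic in $\tau_0$. Its poles are the points of order $n\ge1$, and they are simple with residue $-\frac12n(n+1)$. Moreover $T_{1,11}=\frac12(h^2-y)$, and $y$ solves (1.6).*

*Proof.* By (3.3), the row solutions of polynomial growth at $\tau\in\mathcal N$ are $[\chi](\zeta)(\mathbb I+\mathbf H\zeta^{-1}+\cdots)$, where $\chi$ runs over the Laurent polynomials in $\Lambda(\tau,1)$. Let $\Theta$ be the polynomial of this lattice. By Lemma 2.3, $\tau$ has order $0$ exactly when $\Theta(0)\ne0$. The first row of $\mathbf T$ then has symbol $1-h\zeta^{-1}+\cdots$, so
$$h=-\Theta'(0)/\Theta(0)+(\text{a function analytic in }\mathcal N).$$

Take $\tau=\tau^*+(\lambda u_0,0,\dots,0)$ with $|u_0|=1$. Lemma 3.3 gives $\Lambda(\tau,\lambda)\to\Lambda_n(u_0w)$, uniformly in $u_0$. The limit has polynomial $(u+u_0)^{n(n+1)/2}$. Therefore $\tau$ has order $0$ for small $\lambda$, and $\lambda u_0h\to-\frac12n(n+1)$.

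Now let $n=0$ and $a:=T_{1,11}=-T_{1,22}$. Liouville's theorem gives
$$\boldsymbol\Psi'\boldsymbol\Psi^{-1}=\mathbf S'\mathbf S^{-1}-\mathbf S\begin{bmatrix}0&-i\\ i\xi&0\end{bmatrix}\mathbf S^{-1}=\begin{bmatrix}h&i\\-i(\xi-2a)&-h\end{bmatrix}.$$
The $\xi^{-1}$ term of the $(1,2)$ entry yields $h'=h^2-2a$. Hence $\Psi_{11}$ and $\Psi_{12}$ solve $\psi''=(\xi+2y)\psi$, with Wronskian $i$.

It follows that $\mathcal R:=-2i\zeta T_{11}T_{12}$, which has an expansion in $\xi^{-1}$ beginning with $1$, satisfies (1.5). For $\partial=\partial_\xi$, the entire function (3.4) equals $i\zeta^{-1}\mathcal R\,\partial_\xi\vartheta+\mathcal O(\xi^{-2})$. The vanishing of its $\xi^{-1}$ coefficient is (1.6). ∎

### 3.3. Existence of poles of maximal order

We use a theorem of Nevanlinna [14]; see also [18, Chapter 8].

**(N)** Let $a_j\in\mathbb C\cup\{\infty\}$, $j\in\mathbb Z/m\mathbb Z$, take at least three values and satisfy $a_j\ne a_{j+1}$. Then there are a monic polynomial $V$ of degree $m-2$ and independent solutions $u_1,u_2$ of $u_{\xi\xi}=Vu$ such that $u_1/u_2\to a_j$ along $\arg\xi=2\pi j/m$.

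**Lemma 3.5.** *There is a point $\tau^*$ of order $k$.*

*Proof.* Take $m=2k+3$ and indices $|j|\le k+1$. Put $a_j=\infty$ for $j\equiv k\pmod 2$. For the other indices, put $a_j=0$ if $j<p$ and $a_j=1$ if $j>p$. Apply (N), and rescale $\xi$ by a positive factor so that $V=4\xi^{2k+1}+\cdots$. Define $\tau^*$ by $\partial_\xi\vartheta=\sqrt V+\mathcal O(\xi^{-3/2})$, with the appropriate sign of the root.

The subdominant solution on the ray $\arg\xi=\alpha_j$ is $u_2$, $u_1$ or $u_1-u_2$, according as $a_j$ is $\infty$, $0$ or $1$. It is $\mathcal O(V^{-1/4}e^{\mp\vartheta})$ for $\alpha_{j-1}\le\arg\xi\le\alpha_{j+1}$, with the upper sign when $j\equiv k+1\pmod2$ [18].

Consider the row solution $(u_1,u_2-u_1)\mathbf Ce^{\vartheta\sigma_3}$. In the four sectors, $(u_1,u_2-u_1)\mathbf C$ equals
$$(u_1,u_2-u_1),\qquad(u_1,u_2),\qquad(u_1-u_2,u_2),\qquad(u_1-u_2,u_1).$$
Between any two consecutive rays $\alpha_j$, these entries are the two corresponding subdominant solutions, with exponential factors $e^{-\vartheta}$ and $e^{\vartheta}$ in that order. The row solution is therefore $\mathcal O(V^{-1/4})=\mathcal O(|\zeta|^{-k-1/2})$. Its existence shows that the order is at least $k$, and Lemma 3.2 gives equality. ∎

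## 4. Steepest Descent Analysis Near the Catastrophe

### 4.1. The modified $g$-function

We keep the branch point at $i$ and put
$$g_P:=g-i\big(RP-(RP)_{\rm pol}\big),\qquad\phi_P:=2if_P-2g_P=\phi+2iRP.$$
These functions satisfy condition 2 of Definition 1.1. The price is that $\phi_P$ vanishes in general only like $(z-i)^{1/2}$. The following normal form is of the type introduced in [5].

**Lemma 4.1.** *For small $P$ there are $s(P)\in\mathbb C^{k+1}$ and an odd function $\zeta_P(w)=\zeta_0(w)(1+\mathcal O(|P|))$, analytic in a fixed disk, such that $\phi_P=2\vartheta(\zeta_P;s(P))$. The map $s$ is a real-analytic local diffeomorphism with $s(0)=0$. Its linear part $\dot s$ is determined by*
$$\sum_{j=0}^k\dot s_j(P)\zeta_0^{2j+1}\equiv iRP\pmod{w^{2k+3}}.\tag{4.1}$$

*Proof.* Let $\mathcal B$ be the Banach space of bounded odd analytic functions of $\zeta_0$ on a small disk. The polynomial map $(\zeta,s)\mapsto\vartheta(\zeta;s)$ from $\mathcal B\times\mathbb C^{k+1}$ to $\mathcal B$ has derivative
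$$(\dot\zeta,\dot s)\mapsto4(-1)^{k+1}\zeta_0^{2k+2}\dot\zeta+\sum_j\dot s_j\zeta_0^{2j+1}$$
at $(\zeta_0,0)$. This is an isomorphism. The inverse function theorem, applied to $\frac12\phi_P\in\mathcal B$, gives $\zeta_P$, $s$ and (4.1).

If $\dot s(P)=0$, then $P$ vanishes to order $k+1$ at $i$, and hence also at $-i$. Thus $P=0$. Both spaces have real dimension $2k+2$, so $\dot s$ is invertible. ∎

With (1.4) we have $\phi_P/\epsilon=2\vartheta(\zeta_P/\delta;\tau)$. Bounded $\tau$ corresponds to $P=\mathcal O(\delta^2)$.

### 4.2. Opening lenses

Let $\mathbf M$ solve Riemann–Hilbert Problem 1.1 with phase $f_P$ and $x=t=0$. We work only in $\mathbb C_+$. The jump condition and the symmetry show that $\mathbf M_+(\mathbb I-r\sigma_-)$ is unitary on $\mathbb R$. In particular, $\mathbf M$ is bounded for each $\epsilon$. Define
$$\mathbf O:=\mathbf Me^{-g_P\sigma_3/\epsilon}\times\begin{cases}\mathbb I-e^{\phi_P/\epsilon}\sigma_-&\text{in }\Omega_0,\\(\mathbb I-e^{\phi_P/\epsilon}\sigma_-)(\mathbb I+e^{-\phi_P/\epsilon}\sigma_+)&\text{in }\Omega_+,\\ \mathbb I-e^{-\phi_P/\epsilon}\sigma_+&\text{in }\Omega_-,\\ \mathbb I&\text{elsewhere.}\end{cases}$$

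Orient the arcs away from $i$. The jump of $\mathbf O$ is $\mathbb I+e^{-\phi_P/\epsilon}\sigma_+$ on $\ell_\pm$ and $\mathbb I-e^{\phi_P/\epsilon}\sigma_-$ on $\gamma$. On $\beta$ the boundary values of $\phi_P$ sum to zero, so the value of $\mathbf O$ from $\Omega_+$ is its value from $\Omega_-$ times $\mathbf J$. Near $i$ these are the jumps of Riemann–Hilbert Problem 3.1, with $\zeta=\zeta_P/\delta$.

On $\mathbb R$ the matrix $\mathbf O\mathbf D$ is unitary, where
$$\mathbf D:=\begin{cases}\mathbb I-re^{-2g_P/\epsilon}\sigma_-&\text{on }\mathbb R\setminus[\nu,\mu],\\ \mathbb I&\text{on }(\nu,\mu'),\\ \mathbb I-e^{-\phi_P/\epsilon}\sigma_+&\text{on }(\mu',\mu).\end{cases}$$
Condition 3 gives $|\mathbf D-\mathbb I|\le e^{-c|z-\mu|/\epsilon}$.

Let $U$ be a small fixed neighborhood $\{|W|<\text{const}\}$ of $i$. For small $P$ the jumps on $\gamma\setminus U$ and $\ell_+\setminus U$ are exponentially close to $\mathbb I$. Since $RP$ is real on $\mathbb R$, we also have $|\operatorname{Re}(iRP)|\le C|P||z-\mu|$ on $\ell_-\setminus U$. After decreasing $c$,
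$$|e^{-\phi_P/\epsilon}|\le e^{-c|z-\mu|/\epsilon}\quad\text{on }\ell_-\setminus U.\tag{4.2}$$

### 4.3. Parametrix and error analysis

**Proposition 4.2.** *Let $m\in\{1,3\}$, and let $\tau$ range over a bounded subset of $\mathcal N$. Suppose that $\widehat{\mathbf T}=\mathbf F(\zeta;\tau)(\mathbb I+\mathcal O(\zeta^{-m}))$ uniformly, also in the enlarged sectors, for frames $\mathbf F$ whose lattices $\Lambda_{\mathbf F}$ lie in a fixed $\mathcal X_N$. Then, uniformly,*
$$q_\epsilon[P]=\mathcal Q(\Lambda)+\mathcal O(\delta^m),\qquad\Lambda:=\Lambda_{\mathbf F}\circ(\zeta_P/\delta).$$

*Proof.* **The parametrix.** Put $\mathbf Y:=\mathbf Y(w;\Lambda)$. It has the jump $\mathbf J$ on $\beta$ and is unitary on $\mathbb R$. By compactness of $\mathcal X_N$, it is uniformly bounded outside $U$ and uniformly Lipschitz on $\ell_-\setminus U$. Define
$$\dot{\mathbf O}:=\mathbf Y\ \text{ outside }U,\qquad\dot{\mathbf O}:=\mathbf Y\,\mathbf F(\zeta_P/\delta;\tau)^{-1}\,\widehat{\mathbf T}(\zeta_P^2/\delta^2;\tau)\ \text{ in }U.$$
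The images of the arcs lie within an angle $\mathcal O(|P|)$ of the rays, and we use the continuations of $\widehat{\mathbf T}$ from Lemma 3.1.

The factor $\mathbf Y\mathbf F^{-1}$ is analytic in $U$. Indeed, the two sets of symbols generate the same lattice, and $(\zeta_P/w)^{1/2}$ is a unit of $\mathcal E$. Hence $\mathbf O\dot{\mathbf O}^{-1}$ is analytic in $\mathbb C_+$ off
$$\Gamma:=\partial U\cup\big((\gamma\cup\ell_+\cup\ell_-)\setminus U\big).$$
Its jump $\mathbf V$ is $\mathbb I+\mathcal O(\delta^m)$, except on $\ell_-$. There $\mathbf V=\mathbb I+e^{-\phi_P/\epsilon}\mathbf N$, where $\mathbf N:=\mathbf Y\sigma_+\mathbf Y^{-1}$ satisfies $\mathbf N^2=0$. From (4.2) and $\epsilon\le\delta^m$ we get
$$\|\mathbf V-\mathbb I\|_1=\mathcal O(\delta^m),\qquad\|\mathbf V-\mathbb I\|_2=\mathcal O(\delta^{m/2}),\qquad\|\mathbf V\|_\infty=\mathcal O(1).$$

**Removing the jumps on $\Gamma$.** Let $\mathcal C\mathbf A:=C_-(\mathbf A(\mathbf V-\mathbb I))$ on $L^2(\Gamma)$, where $C_-$ is the boundary value of the Cauchy integral. Split $\mathcal C=\mathcal C_1+\mathcal C_2$, where $\mathcal C_1$ is the contribution of $\ell_-$. Then $\|\mathcal C_1\|=\mathcal O(1)$ and $\|\mathcal C_2\|=\mathcal O(\delta^m)$. For $z\in\ell_-\setminus U$, nilpotency gives
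$$(\mathcal C_1\mathbf A)(z)\mathbf N(z)=\frac1{2\pi i}\int_{\ell_-\setminus U}\mathbf A(z')e^{-\phi_P(z')/\epsilon}\mathbf N(z')\frac{\mathbf N(z)-\mathbf N(z')}{z'-z}\,dz'.$$
The difference quotient is bounded, so $\|\mathcal C_1^2\|\le C\|e^{-\phi_P/\epsilon}\|_2^2=\mathcal O(\epsilon)$. Thus $\|\mathcal C^2\|\to0$, and $(1-\mathcal C)^{-1}=(1+\mathcal C)(1-\mathcal C^2)^{-1}$ is uniformly bounded.

It follows that there is a matrix $\mathbf X$ on $\mathbb C\setminus\Gamma$ with jump $\mathbf V$, determinant $1$, and limit $\mathbb I$ at infinity. The matrix $\mathbf X-\mathbb I$ is the Cauchy integral of $\mathbf X_-(\mathbf V-\mathbb I)$. This density is $\mathcal O(\delta^{m/2})$ in $L^2$ and $\mathcal O(\delta^m)$ in $L^1$. Therefore
$$\|\mathbf X-\mathbb I\|_{L^2(\mathbb R)}=\mathcal O(\delta^{m/2}),\qquad\lim_{z\to\infty}z(\mathbf X-\mathbb I)=\mathcal O(\delta^m).\tag{4.3}$$

The error $\mathbf E:=\mathbf O\dot{\mathbf O}^{-1}\mathbf X^{-1}$ is analytic in $\mathbb C_+$. For fixed $\epsilon$, $\mathbf O\dot{\mathbf O}^{-1}$ is bounded, and both $\mathbf O\dot{\mathbf O}^{-1}-\mathbb I$ and $\mathbf X^{-1}-\mathbb I$ have bounded $L^2$ norms on horizontal lines. Hence $\mathbf E-\mathbb I\in H^2(\mathbb C_+)$.

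**The estimate on the real axis.** Put $\mathbf A:=\mathbf Y\mathbf D\mathbf Y^{-1}$ and $\mathbf B:=\mathbf X\mathbf A$. Then $\mathbf A$ is bounded, $\|\mathbf A-\mathbb I\|_1=\mathcal O(\epsilon)$, and $\|\mathbf B-\mathbb I\|_2=\mathcal O(\delta^{m/2})$. Since $\mathbf O\mathbf D=\mathbf E\mathbf B\mathbf Y$, we have $\mathbf E\mathbf B\in SU(2)$. In particular, $|\mathbf E|=|\mathbf B^{-1}|=|\mathbf B|$.

Any $2\times2$ matrix $\mathbf K$ of determinant $1$ satisfies
$$|\mathbf K|^2=2+|\mathbf K-\mathbb I|^2-2\operatorname{Re}\det(\mathbf K-\mathbb I).$$
The function $\det(\mathbf E-\mathbb I)$ lies in the Hardy space $H^1(\mathbb C_+)$, so its integral over $\mathbb R$ is zero. Integration therefore gives $\|\mathbf E-\mathbb I\|_2^2\le2\|\mathbf B-\mathbb I\|_2^2=\mathcal O(\delta^m)$.

Write $\mathbf E\mathbf B=\mathbf E+\mathbf X-\mathbb I+\mathbf G$, where $\mathbf G:=\mathbf X(\mathbf A-\mathbb I)+(\mathbf E-\mathbb I)(\mathbf B-\mathbb I)$. Then $\|\mathbf G\|_1=\mathcal O(\delta^m)$. The relation between the off-diagonal entries of a matrix in $SU(2)$ reads
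$$(E_{12}+\overline{X_{21}})+(\overline{E_{21}}+X_{12})=-(G_{12}+\overline{G_{21}}).$$
The first bracket lies in $H^2(\mathbb C_+)$ and the second in $H^2(\mathbb C_-)$. Hence, for $z\in\mathbb C_+$,
$$E_{12}(z)+\overline{X_{21}(\bar z)}=-\frac1{2\pi i}\int_{\mathbb R}\frac{G_{12}(z')+\overline{G_{21}(z')}}{z'-z}\,dz'.$$
With (4.3) this gives $\lim_{z\to i\infty}zE_{12}=\mathcal O(\delta^m)$. Near infinity $\mathbf M=\mathbf E\mathbf X\mathbf Ye^{g_P\sigma_3/\epsilon}$, so (2.3) completes the proof. ∎

## 5. Proofs of Theorems 1.1 and 1.2

### 5.1. Away from the poles

Write the traceless matrix $\mathbf T_1$ as $\mathbf N_1+\mathbf N_2+\mathbf N_3$, where the summands are multiples of the nilpotent matrices $\sigma_+$, $\sigma_-$ and $\sigma_3+\mathbf J$. The frame $\mathbf F:=\prod_j(\mathbb I+\mathbf N_j\xi^{-1})\,\mathbf Z_0$ satisfies the hypothesis of Proposition 4.2 with $m=3$ and $N=6$.

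Put $a:=\frac12(h^2-y)$. By Lemma 3.4, the lattice $\Lambda$ is generated by
$$\chi_1=1-\delta h\zeta_P^{-1}+\delta^2a\zeta_P^{-2}+\mathcal O(\delta^3),\qquad\chi_2=\zeta_P-\delta^2a\zeta_P^{-1}+\mathcal O(\delta^3),$$
where the estimates refer to Laurent coefficients modulo $w^6\mathcal H$. The elements $\zeta_P^{2j}\chi_1,\zeta_P^{2j}\chi_2$, $0\le j\le2$, are $\mathcal O(\delta)$-close to $1,\zeta_P,\dots,\zeta_P^5$. So the corresponding $6$-plane is the graph of an operator $A=\mathcal O(\delta)$ from the nonnegative to the negative powers of $w$.

Among these six elements, all except $\chi_1$ have constant term $\mathcal O(\delta^2)$. All except $\chi_1,\chi_2$ have principal part $\mathcal O(\delta^3)$. Since $\zeta_P$ is odd and equals $\zeta_0(1+\mathcal O(\delta^2))$, we find in turn
$$Aw^j=\mathcal O(\delta^3)\ \ (j\ge2),\qquad Aw=-\frac{\delta^2\kappa^2a}{w}+\mathcal O(\delta^3),\qquad A1=-\frac{\delta\kappa h}{w}+\frac{\delta^2\kappa^2a}{w^2}+\mathcal O(\delta^3).$$

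The orthogonal projection onto the graph differs from the projection onto the nonnegative powers by $A+A^\dagger+AA^\dagger-A^\dagger A+\mathcal O(\delta^3)$. By (2.2), $\mathcal Q(\Lambda)-1$ is twice the kernel of this difference at $(-1,1)$. Up to $\mathcal O(\delta^3)$, the four terms contribute
$$\delta\kappa h+2\delta^2\kappa^2a,\qquad\overline{-\delta\kappa h+2\delta^2\kappa^2a},\qquad-\delta^2|\kappa h|^2,\qquad-\delta^2|\kappa h|^2.$$
Hence
$$\mathcal Q(\Lambda)=1+4i\delta\operatorname{Im}\{\kappa h\}-8\delta^2(\operatorname{Im}\{\kappa h\})^2-4\delta^2\operatorname{Re}\{\kappa^2y\}+\mathcal O(\delta^3).$$
Covering the compact set by finitely many neighborhoods $\mathcal N$ proves Theorem 1.1. ∎

### 5.2. Near the poles

Apply Proposition 4.2 with $m=1$ and the frame of Lemma 3.2. This gives $q_\epsilon[P]=\mathcal Q(\Lambda(\tau,\delta)\circ\zeta_P)+\mathcal O(\delta)$.

The substitutions by $\zeta_P$ and by $\zeta_0$ are invertible linear maps of $w^{-n}\mathcal H/w^n\mathcal H$ that differ by $\mathcal O(\delta^2)$. Since $\mathcal Q$ is smooth on the compact Grassmannian,
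$$q_\epsilon[P]=\mathcal Q\big(\Lambda(\tau,\delta)\circ\zeta_0\big)+\mathcal O(\delta).\tag{5.1}$$
This is the formula of Theorem 1.2. The bound follows from Lemma 2.2, the inequality $n\le k$, and a finite covering. ∎

## 6. Proof of Theorem 1.3

### 6.1. Reduction to a family depending on $\delta^2$

Let $P=x+2tz$. Define real-linear maps $L_j:\mathbb C\to\mathbb C$ by $L_j(-2\kappa(x+2it)):=\dot s_j(P)$. We have
$$iRP=-2(x+2it)w-2(x+6it)w^3+\cdots.$$
Hence (1.2) and (4.1) give $L_0(v)=v$ and
$$\dot s_1(P)=-2\kappa^3\big(\kappa_1(x+2it)+x+6it\big).\tag{6.1}$$
For bounded $v$ we have $\tau_j=\delta^{2j}\big(L_j(v)+\mathcal O(\delta^{2k+2})\big)$.

Fix any $v^*\in\mathbb C$, and let $n$ be the order of $\tau^*=(v^*,0,\dots,0)$. Put
$$\mathcal L(v,\delta,\lambda):=\Lambda\big((\delta^{2j}L_j(v))_{j=0}^k,\ \lambda\big).$$
Consider a sequence along which $\delta\to0$, $\lambda\to0$, $v\to v^*$ and $\mathcal L(v,\delta,\lambda)\to\Lambda$. Lemma 3.3, together with (1.3) and (5.1) for the last statement, gives the following.

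* **(a)** If $\delta/\lambda\to0$ and $(\tilde v-v)/\lambda\to u$, then $\mathcal L(\tilde v,\delta,\lambda)\to e^{uw}\Lambda$.
* **(b)** If $\lambda=\delta$ and $(\tilde v-v)/\delta\to u$, then $\mathcal L(\tilde v,\delta,\delta)\to\exp\big(\sum_jL_j(u)w^{2j+1}\big)\Lambda$.
* **(c)** If $\lambda=\delta$, then $e^{-2it/\epsilon}q(x,t)\to\mathcal Q(\Lambda\circ\zeta_0)$.

### 6.2. Locating the spikes

Suppose $n\ge1$. We build a tree by a Newton–Puiseux procedure, and show that no even denominator appears in it.

A *node* is a triple $(c,D,\omega)$ such that $D$ is odd, $\omega\in\frac2D\mathbb Z\cap[0,1)$, and $c(\delta)$ is a polynomial in $\delta^{2/D}$ with $c(0)=v^*$. The maps $L_j$ are real-linear and $\delta>0$. So the parameters of $\mathcal L(c(\delta),\delta,1)$ are convergent power series in $\delta^{2/D}$, vanishing at $\delta=0$. The roots of its polynomial $\Theta$ are Puiseux series in $\delta$.

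Call a root *active* if it is $o(\delta^\omega)$. Let $d$ be the number of active roots, counted with multiplicity. The initial node is $(v^*,1,0)$, and for it $d=\frac12n(n+1)$.

Given a node with $d\ge1$, let $\omega'>\omega$ be the smallest leading exponent of an active root. Put $\omega'=\infty$ if all active roots vanish identically. If $\omega'\ge1$, the node is a *leaf*.

Otherwise write $\omega'=2a/(D\rho)$ with $a,\rho$ coprime. By Lemma 2.4 the limit
$$\Lambda':=\lim_{\delta\downarrow0}\mathcal L(c(\delta),\delta,\delta^{\omega'})$$
exists. By Lemma 2.3, $\Theta_{\Lambda'}$ has degree $d$ and has a nonzero root. Thus $\Lambda'$ is not of the form $\Lambda_{n'}(0)$, and Lemma 2.4 shows that **$\rho$ is odd**.

For each distinct root $u$ of $\Theta_{\Lambda'}$ we may therefore form the node
$$(c+u\delta^{\omega'},\ D\rho,\ \omega').$$
These are the *children* of the given node. By (a) and Lemma 2.3, the number of active roots of a child is the multiplicity of $u$. These numbers are positive and add up to $d$.

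The tree is finite. If $\rho>1$, the roots of $\Theta_{\Lambda'}$ are invariant under a nontrivial rotation and are not all zero, so every child has smaller $d$. Along any branch, $D$ therefore changes only finitely often. While $D$ is constant, $\omega$ increases strictly within the finite set $\frac2D\mathbb Z\cap[0,1)$.

Let $c_j$ be the polynomials at the leaves, and let $d_j$ be their numbers of active roots. At a leaf, apply Lemma 2.4 with exponent $1$. Since $D$ is odd, we have $a=D$ and $\rho=2$. Hence
$$\mathcal L(c_j(\delta),\delta,\delta)\to\Lambda_{n_j}(0),\qquad\tfrac12n_j(n_j+1)=d_j.\tag{6.2}$$

Let $(x_j,t_j)$ be the point with $v$-coordinate $c_j(\delta)$. Two distinct leaves separate at an exponent $\omega'<1$, so $|c_j-c_l|/\delta\to\infty$ for $j\neq l$. Also $\sum_jd_j=\frac12n(n+1)$. This proves statement 1.

### 6.3. There are no other spikes

**Lemma 6.1.** *Suppose that, along a sequence, $\delta\to0$, $v\to v^*$ and $\mathcal L(v,\delta,\delta)\to\Lambda\ne\mathcal H$. Then $v-c_j(\delta)=\mathcal O(\delta)$ for some $j$, along a subsequence.*

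*Proof.* Since $\Lambda\ne\mathcal H$, the polynomial of $\mathcal L(v,\delta,1)$ has a root of size $\mathcal O(\delta)$. Consequently,
$$\text{if }\delta/\lambda\to0,\text{ then every limit of }\mathcal L(v,\delta,\lambda)\text{ has }\Theta(0)=0.\tag{6.3}$$

Suppose that $v-c(\delta)=o(\delta^\omega)$ for some node. This is true for the initial node. We claim that $v-c=\mathcal O(\delta^{\min(\omega',1)})$.

If not, put $\lambda:=|v-c|$. Pass to a subsequence along which $\lambda/\delta^{\min(\omega',1)}\to\infty$, $(v-c)/\lambda\to u_0$, and $\mathcal L(c,\delta,\lambda)$ converges. On the scale $\lambda$ the active roots tend to $0$ and the others escape. The limit therefore has polynomial $u^d$. By (a), the limit of $\mathcal L(v,\delta,\lambda)$ has polynomial $(u+u_0)^d$ with $|u_0|=1$. This contradicts (6.3) and proves the claim.

If the node is a leaf, we are done. Otherwise, along a subsequence, $(v-c)/\delta^{\omega'}\to u$. By (a) and (6.3), $\Theta_{\Lambda'}(u)=0$. Our supposition then holds for the child attached to $u$. After finitely many steps we reach a leaf. ∎

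### 6.4. Completion of the proof

To prove (1.9), take any sequence with $\delta\to0$ and $v\in K$. It suffices to show that the error tends to zero along a subsequence. We may assume that $v\to v^*$, that $\mathcal L(v,\delta,\delta)$ converges, and that each quotient $(v-c_j)/\delta$ either converges or tends to infinity. There are finitely many such quotients by Lemma 3.4, and at most one of them converges.

If none converges, the limit lattice is $\mathcal H$, by Lemma 6.1 or trivially if $n=0$. By (c), the left side of (1.9) tends to $1$. Every term of the sum tends to $0$.

Suppose instead that $(v-c_j)/\delta\to-2\kappa(X+2iT)$. This means that $(x-x_j,t-t_j)/\epsilon\to(X,T)$. By (6.2), (b), (c) and (4.1), the left side of (1.9) tends to
$$\mathcal Q\big(\Lambda_{n_j}(\theta^{X,T})\big)=B_{n_j}(X,T).$$
Here we used $n_j\le k$ and the invariance of $\Lambda_{n_j}(0)$ under odd changes of coordinate. The other terms of the sum tend to $0$. This proves statement 2.

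For statement 3 we may assume $n\ge2$. For real $(x,t)\ne0$, the number $(x+6it)/(x+2it)-2$ has modulus $1$. Hence (6.1) and the hypotheses give $L_1(v^*)\ne0$. Lemma 3.3, with base point $\tau^*$ and $\lambda=\delta^{2/3}$, gives
$$\mathcal L(v^*,\delta,\delta^{2/3})\to\Lambda_n\big(L_1(v^*)w^3\big).$$
By (YV), the initial node has $\omega'=\frac23$ and each of its children has $d=1$. So $d_j=1$ at every leaf. The final assertion of the theorem follows from (1.8). ∎

## 7. Proof of Theorem 1.4

Let $\tau^*$ have order $k$, as in Lemma 3.5, and put $\Lambda:=\Lambda_n(\theta)\circ\zeta_0^{-1}$. By Lemma 2.1 we can choose lattices $\Lambda_k(\theta^\delta)\to\Lambda$, converging so slowly that $\delta^{2j+1}\theta_j^\delta\to0$ for $j<k$.

The Jacobian in Lemma 3.2 is invertible. So there are points $\tau(\delta)\to\tau^*$ with $\theta_j(\tau(\delta))=\delta^{2j+1}\theta^\delta_j$, and then $\Lambda(\tau(\delta),\delta)\to\Lambda$. Define $P_\epsilon=\mathcal O(\delta^2)$ by $s_j(P_\epsilon)=\delta^{2k+2-2j}\tau_j(\delta)$.

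For bounded $(X,T)$, adding $\epsilon(X+2Tz)$ to $P_\epsilon$ changes $\tau_j$ by
$$\delta^{2j+1}\big(\dot s_j(X+2Tz)+\mathcal O(\delta^2)\big).$$
Lemma 3.3, (4.1) and (5.1) now show that $q_\epsilon[P_\epsilon+\epsilon(X+2Tz)]\to B_n(X,T;\theta)$ along every convergent sequence of points $(X,T)$. With (1.3), this is the required locally uniform convergence.

It remains to find the heights. The value $3$ is attained by $B_1$. For $k\ge2$ and $a\ge0$, put $H(a):=\sup|B_k(\cdot,\cdot\,;aw^3)|$. This function is continuous, because $B_k\to1$ at infinity locally uniformly in $a$. The supremum is attained whenever it exceeds $1$, and $H(0)=2k+1$.

Let $a\to\infty$, with $(X,T)$ arbitrary, and put $\lambda:=\max(a^{1/3},|X+2iT|)$. Every limit of $\Lambda_k(aw^3+\theta^{X,T})\circ(w/\lambda)$ has the form $\Lambda_k(u_0w+a_0w^3)$ with $(u_0,a_0)\ne(0,0)$. By (YV) and Lemma 2.3, its polynomial has at most a simple root at $0$.

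At most one root for the unscaled lattice can therefore remain bounded, so every limit of that lattice has order at most $1$. Lemma 2.2 gives $\limsup_{a\to\infty}H(a)\le3$. By the intermediate value theorem, $H$ takes every value in $(3,2k+1]$. ∎

## Appendix A. Proof of Proposition 1.1

Let $a:=k+\frac32$ and $W:=(z-i)/(z+i)$. Take $\mu=0$, and let $\beta$ be the segment $[0,i]$, whose image is $[-1,0]$. Put $\phi:=2\vartheta(W^{1/2};0)$. Then
$$\operatorname{Re}\phi=\frac4a|W|^a\sin\big(a(\pi-|\arg W|)\big).\tag{A.1}$$

On the closed unit disk of the $W$-plane define $f$ by
$$2if:=\frac4\pi\Big(\frac1{a^2}+2\sum_{m\ge1}\frac{(-W)^m}{a^2-m^2}\Big).$$
The Fourier series of $\cos(a\varphi)$ on $[-\pi,\pi]$ shows that $\operatorname{Re}(2if)=\operatorname{Re}\phi$ for $|W|=1$. Hence $g:=if-\frac12\phi$ is imaginary on $\mathbb R$. It vanishes at $W=1$ and is analytic there by reflection, so $g=\mathcal O(z^{-1})$.

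Let $\gamma$ and $\ell_+$ be the preimages of the radii with arguments $\alpha_k$ and $\alpha_{k+1}$. They end at
$$\nu=-\cot\tfrac12\alpha_k<\mu'=-\cot\tfrac12\alpha_{k+1}<0.$$
Let $\ell_-$ begin along the radius with argument $\alpha_{-k-1}$, remain in the sector $-\pi<\arg W\le\alpha_{-k-1}$, and reach $W=-1$ at an angle $\frac\pi4$ to $\beta$. Formula (A.1) gives all the required inequalities for $\operatorname{Re}\phi$. It also gives $\operatorname{Im}f(0)=0$ and $\operatorname{Im}f(\nu)>0$.

Finally, keep $g$ and redefine $f$ on $\mathbb R\setminus[\nu,0]$ by
$$f(z):=f(0)+iz\ \ (z>0),\qquad f(z):=f(\nu)+i(\nu-z)\ \ (z<\nu).$$
All the conditions of Definition 1.1 now hold, with $p=k$, $\kappa=1$ and $\kappa_1=0$. ∎

## References

1. M. Adler and J. Moser, On a class of polynomials connected with the Korteweg–de Vries equation, *Comm. Math. Phys.* 61 (1978), 1–30.
2. N. Akhmediev, A. Ankiewicz and J. M. Soto-Crespo, Rogue waves and rational solutions of the nonlinear Schrödinger equation, *Phys. Rev. E* 80 (2009), 026601.
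3. M. Bertola and A. Tovbis, Universality for the focusing nonlinear Schrödinger equation at the gradient catastrophe point: rational breathers and poles of the tritronquée solution to Painlevé I, *Comm. Pure Appl. Math.* 66 (2013), 678–752.
4. D. Bilman and P. D. Miller, A robust inverse scattering transform for the focusing nonlinear Schrödinger equation, *Comm. Pure Appl. Math.* 72 (2019), 1722–1805.
5. C. Chester, B. Friedman and F. Ursell, An extension of the method of steepest descents, *Proc. Cambridge Philos. Soc.* 53 (1957), 599–611.
6. T. Claeys, Pole-free solutions of the first Painlevé hierarchy and non-generic critical behavior for the KdV equation, *Physica D* 241 (2012), 2226–2236.
7. P. A. Clarkson and E. L. Mansfield, The second Painlevé equation, its hierarchy and associated special polynomials, *Nonlinearity* 16 (2003), R1–R26.
8. B. Dubrovin, T. Grava and C. Klein, On universality of critical behavior in the focusing nonlinear Schrödinger equation, elliptic umbilic catastrophe and the tritronquée solution to the Painlevé-I equation, *J. Nonlinear Sci.* 19 (2009), 57–94.
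9. S. Fukutani, K. Okamoto and H. Umemura, Special polynomials and the Hirota bilinear relations of the second and the fourth Painlevé equations, *Nagoya Math. J.* 159 (2000), 179–200.
10. K. Kajiwara and Y. Ohta, Determinant structure of the rational solutions for the Painlevé II equation, *J. Math. Phys.* 37 (1996), 4693–4704.
11. H. Lin and L. Ling, Rogue wave patterns associated with Adler–Moser polynomials featuring multiple roots in the nonlinear Schrödinger equation, arXiv:2405.19602.
12. B.-Y. Lu and P. D. Miller, Universality near the gradient catastrophe point in the semiclassical sine-Gordon equation, arXiv:1912.09037.
13. D. Masoero, Poles of intégrale tritronquée and anharmonic oscillators. A WKB approach, *J. Phys. A* 43 (2010), 095201.
14. R. Nevanlinna, Über Riemannsche Flächen mit endlich vielen Windungspunkten, *Acta Math.* 58 (1932), 295–373.
15. A. Pressley and G. Segal, *Loop Groups*, Oxford University Press, 1986.
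16. G. Segal and G. Wilson, Loop groups and equations of KdV type, *Publ. Math. IHÉS* 61 (1985), 5–65.
17. S. Shimomura, Poles and α-points of meromorphic solutions of the first Painlevé hierarchy, *Publ. Res. Inst. Math. Sci.* 40 (2004), 471–485.
18. Y. Sibuya, *Global Theory of a Second Order Linear Ordinary Differential Equation with a Polynomial Coefficient*, North-Holland, 1975.
19. A. Tovbis and S. Venakides, Nonlinear steepest descent asymptotics for semiclassical limit of integrable systems: continuation in the parameter space, arXiv:0902.1123.
20. A. Tovbis, S. Venakides and X. Zhou, On semiclassical (zero dispersion limit) solutions of the focusing nonlinear Schrödinger equation, *Comm. Pure Appl. Math.* 57 (2004), 877–985.
21. L. Wang, C. Yang, J. Wang and J. He, The height of an $n$th-order fundamental rogue wave for the nonlinear Schrödinger equation, *Phys. Lett. A* 381 (2017), 1714–1718.
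22. B. Yang and J. Yang, Rogue wave patterns in the nonlinear Schrödinger equation, *Physica D* 419 (2021), 132850.
23. B. Yang and J. Yang, Triangular rogue clusters associated with multiple roots of Adler–Moser polynomials in integrable systems, *Physica D* 483 (2025), 134921.
24. X. Zhou, The Riemann–Hilbert problem and inverse scattering, *SIAM J. Math. Anal.* 20 (1989), 966–986.
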